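# Gaussian surface area and simple coverings: the sharp constant 1/e

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nazarov's inequality bounds the Gaussian surface area of a polytope with $m$ facets by $\sqrt{2\log m}+2$, while a shifted orthant has area about $e^{-1}\sqrt{2\log m}$. We show that the orthant gives the correct leading constant. This yields the asymptotically sharp anti-concentration inequality for the maximum of a Gaussian vector with arbitrary correlations. The underlying result is that, among rare Gaussian half-spaces at comparable distances from the origin, exactly one occurs with probability at most $1/e+o(1)$. The proof combines an exact entropy inequality for nonnegatively correlated vectors with a positivity theorem for the near-maximizers of a Gaussian process. The same tools settle the high-dimensional form of L. Fejes Tóth's simple covering problem: the largest fraction of $\mathbb R^d$ that congruent balls can cover exactly once tends to $1/e$.

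**MSC:** Primary 60G15, 52C17; secondary 60E15, 52A40.

**Keywords:** Gaussian surface area, anti-concentration, simple covering, positivity principle.

## 1. Introduction

The Gaussian surface area of a polytope measures how much Gaussian mass can lie near its boundary. It has become a standard tool in learning theory (Klivans et al., 2008) and in normal approximation for maxima of many statistics (Chernozhukov et al., 2015, 2017). Its study goes back to Ball (1993) and Nazarov (2003). The basic estimate, due to Nazarov, says that an intersection of $m$ half-spaces has Gaussian surface area
$$\Gamma\le \sqrt{2\log m}+2; \tag{1}$$
see Klivans et al. (2008) and Chernozhukov et al. (2017). A recent preprint (arXiv:2612.24214) gives a version in terms of the Gaussian width of the normals, again with constant 1, and shows that this constant cannot be lowered uniformly over all families of normals. For large $m$, however, the best orthant has area only $(e^{-1}+o(1))\sqrt{2\log m}$. To our knowledge, the leading constant had not been located between $1/e$ and 1.

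The gap comes from one step of the proof of (1). Nazarov erects a prism on each facet and bounds the total mass of the prisms by 1. For independent coordinates, the prisms form the event that exactly one coordinate exceeds its threshold, and the Poisson limit caps its probability at $1/e$. To close the gap, one must show that no dependence structure can spread rare exceedances more evenly than independence does.

The same issue arises in discrete geometry. A question going back to L. Fejes Tóth (1964) asks for the largest part of the plane that congruent discs can cover exactly once; see Balázs (1973) and Blind and Blind (1986), and Edelsbrunner and Iglesias-Ham (2018) for a related problem on three-dimensional lattices. Random centres achieve $1/e$ in every dimension. An upper bound must allow arrangements of arbitrarily large density, since heavy overlap in one region costs nothing elsewhere.

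We treat both problems by running a Brownian motion towards the random point and stopping shortly before it arrives. At that time, the constraints that still matter are each unlikely to be violated, and we prove that their normals are almost nonnegatively correlated. An exact inequality for nonnegative correlations then gives the Poisson bound. In summary:

- **Surface area.** The maximal Gaussian surface area of a polytope with $m$ facets is $(e^{-1}+o(1))\sqrt{2\log m}$.
- **Anti-concentration.** Independent coordinates asymptotically maximize the peak density of the maximum of $m$ standard normal variables.
- **Single exceedances.** Under any correlation matrix, exactly one variable exceeds a high threshold with probability at most $1/e+o(1)$.
- **Simple coverings.** The optimal simply covered fraction of $\mathbb R^d$ tends to $1/e$, with no restriction on the density.

Section 2 gives background, and Section 3 defines the objects we study. Section 4 states the general results, Section 5 applies them to polytopes and balls, and Section 6 discusses related work. The proofs are in the appendices.

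## 2. Background

### 2.1 Gaussian maxima

Throughout, $g$ is a standard Gaussian vector, $\varphi$ and $\Phi$ are the standard normal density and distribution function, and $\bar\Phi=1-\Phi$. The hazard rate $\chi=\varphi/\bar\Phi$ is increasing, and $u\le\chi(u)\le u+1$ for $u\ge0$. We use the following classical facts (Ledoux and Talagrand, 1991, Chapters 1 and 3).

**Theorem 1 (Concentration and Sudakov minoration).** *Let $M=\max_{i\le m}\langle v_i,g\rangle$.*

1. *If all $|v_i|\le1$, then $\mathbb EM\le\sqrt{2\log m}$, and for $s\ge0$ both $\mathbb P(M\ge\mathbb EM+s)$ and $\mathbb P(M\le\mathbb EM-s)$ are at most $e^{-s^2/2}$.*
2. *If $|v_i-v_j|\ge\eta$ for all $i\ne j$, then $\eta\sqrt{\log m}\le c_0\,\mathbb EM$, where $c_0$ is universal.*

### 2.2 Facets and prisms

An *arrangement* is a finite family of half-spaces $\{x:\langle n_i,x\rangle\le u_i\}$ with unit normals $n_i$. We write
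$$\rho_{ij}=\langle n_i,n_j\rangle,\qquad y_i=\langle n_i,g\rangle-u_i,\qquad w=\mathbb E\max_i\langle n_i,g\rangle .$$
The variables $y_j-\rho_{ij}y_i$, $j\neq i$, are jointly independent of $y_i$. Set
$$\nu_i=\mathbb P\big(y_j-\rho_{ij}y_i<0\text{ for all }j\ne i\big),\qquad \sigma_i=\varphi(u_i)\nu_i,\qquad \Gamma=\sum_i\sigma_i .$$
Thus $\nu_i$ is the conditional probability, given $y_i=0$, that all other $y_j$ are negative. For distinct half-spaces whose intersection has nonempty interior, $\Gamma$ is the Gaussian surface area of that intersection.

Nazarov's prisms are the events
$$\Pi_i=\{y_i>0,\ y_j<\rho_{ij}y_i\text{ for all }j\ne i\}.$$
They are disjoint, since on $\Pi_i$ the index $i$ is the unique maximizer of $y$. By independence,
$$\sigma_i=\chi(u_i)\,\mathbb P(\Pi_i). \tag{2}$$

## 3. Isolated exceedances and simple coverings

### 3.1 Half-spaces

It is convenient to treat prisms and single exceedances together. Write $\rho^\pm=\max(\pm\rho,0)$.

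**Definition 2 (Isolated index).** An index $i$ is *isolated* if $y_i>0$ and $y_j<\rho_{ij}^+\,y_i$ for all $j\ne i$.

At most one index is isolated. The index $i$ is isolated on $\Pi_i$, and also almost surely on the event that $y_i$ is the only positive excess. Both statements remain true, and isolation is preserved, when other half-spaces are deleted.

### 3.2 Balls

For a locally finite set $C\subset\mathbb R^d$, let $A(C)$ be the set of points lying in exactly one of the balls $B(c,r)$, $c\in C$. Define
$$\theta_d=\sup_C\ \limsup_{R\to\infty}\frac{\operatorname{vol}\big(A(C)\cap[-R,R]^d\big)}{(2R)^d}.$$
By scaling, $\theta_d$ does not depend on $r$.

## 4. General properties

### 4.1 The Poisson bound

**Theorem 3.** *Fix $\kappa\ge1$. Uniformly over all arrangements with offsets $u_i\in[U/\kappa,U]$,*
$$\mathbb P(\text{some index is isolated})\le e^{-1}+o(1)\qquad\text{as }U\to\infty .$$
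*In particular, the same bound holds for $\sum_i\mathbb P(\Pi_i)$ and for the probability that exactly one $y_i$ is positive.*

There is no condition on the dimension, the number of half-spaces, or their correlations. Theorem 3 rests on the next two results. All three are proved in Appendix A.

### 4.2 Nonnegative correlations

Let $h(x)=x\log(1/x)$ on $[0,1]$, with $h(0)=0$. Note that $x(1-x)\le h(x)\le 1/e$.

**Theorem 4.** *Suppose that all $\rho_{ij}\ge0$, and let $p=\mathbb P(y_i\le0\text{ for all }i)$. Then, for arbitrary real offsets,*
$$\sum_i\nu_i\,h(\Phi(u_i))\le h(p). \tag{3}$$
*Equality holds for orthogonal normals.*

### 4.3 Positivity of near-maximizers

The second result removes the sign condition. If the expected maximum grows at most linearly under the heat flow, then near-maximizers rarely form obtuse angles.

**Theorem 5.** *For all $\Lambda,L\ge1$ and $\varepsilon\in(0,1)$ there is $T_0=T_0(\Lambda,L,\varepsilon)$ with the following property. Let $(a_i,v_i)$ be a random finite nonempty family in $\mathbb R\times\mathbb R^d$ with $|v_i|\le1$, independent of a standard Brownian motion $B$ in $\mathbb R^d$. Put*
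$$X_i(z)=a_i+\langle v_i,z\rangle,\qquad F(z)=\max_iX_i(z).$$
*Suppose that $T\ge T_0$ and*
$$\mathbb E\big[F(B_{T+s})-F(B_T)\big]\le\Lambda s\qquad\text{for }1\le s\le3T_0. \tag{4}$$
*Then, with probability at least $1-\varepsilon$, we have $\langle v_i,v_j\rangle\ge-\varepsilon$ for all $i,j$ such that $X_i(B_T),X_j(B_T)\ge F(B_T)-L$.*

## 5. Special cases

### 5.1 Independent arrangements

Take $m$ orthogonal normals and a common offset $u$ with $\bar\Phi(u)=1/m$. Then
$$\sum_i\mathbb P(\Pi_i)=(1-1/m)^{m-1}\to e^{-1},\qquad \Gamma\sim e^{-1}\sqrt{2\log m}.$$
Thus the constant in Theorem 3 is sharp.

Similarly, place $N$ independent uniform centres in a cubic torus whose volume is $N$ times that of a ball, with $N$ large. The expected simply covered fraction is $(1-1/N)^{N-1}$. Hence $\theta_d\ge1/e$ for every $d$.

### 5.2 Polytopes and Gaussian maxima

**Theorem 6.** *For every $\delta>0$ there is $C_\delta$ such that every arrangement satisfies*
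$$\Gamma\le(e^{-1}+\delta)\,w+C_\delta .$$
*Consequently, the supremum of the Gaussian surface area over polyhedra with at most $m$ facets, in all dimensions, is $(e^{-1}+o(1))\sqrt{2\log m}$.*

**Proof.** Fix $\alpha\in(0,1)$ and put $U=(1+\alpha)w$. We split the indices according to their offsets and apply (2).

Those with $u_i<\alpha w$ contribute at most $\alpha w+1$, because the prisms are disjoint.

Those with $u_i\in[U+k,U+k+1)$, for an integer $k\ge0$, contribute at most
$$(U+k+2)\,\mathbb P\big(\max_i\langle n_i,g\rangle>U+k\big)\le(U+k+2)\,e^{-(\alpha w+k)^2/2}.$$
The sum over $k$ is bounded by a constant depending only on $\alpha$.

For the remaining indices, apply Theorem 3 to their subarrangement with $\kappa=(1+\alpha)/\alpha$. They contribute at most $(U+1)(e^{-1}+\alpha)$ when $w\ge w_0(\alpha)$, and at most $2w_0(\alpha)+1$ otherwise.

Taking $\alpha$ small proves the inequality. The last assertion follows from $w\le\sqrt{2\log m}$ and Section 5.1. ∎

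**Corollary 7.** *Let $(Z_1,\dots,Z_m)$ be centred Gaussian with all variances at least $s^2>0$. For every $z\in\mathbb R^m$, the variable $\max_j(Z_j-z_j)$ has a density bounded by*
$$s^{-1}\big((e^{-1}+\delta)\sqrt{2\log m}+C_\delta\big).$$

**Proof.** Write $Z_j=s_j\langle n_j,g\rangle$ and delete repetitions among the functions $Z_j-z_j$. The maximum is then almost surely attained once. Its density at $x$ is $\sum_i\sigma_i/s_i$, where the $\sigma_i$ are computed with offsets $u_i=(z_i+x)/s_i$. Apply Theorem 6. ∎

### 5.3 Congruent balls

**Theorem 8.** $\displaystyle\lim_{d\to\infty}\theta_d=e^{-1}$.

The lower bound was given in Section 5.1. The upper bound is proved in Appendix C.

## 6. Discussion

Erdős et al. (1964), and recently Hoehner and Kur (2025), study how much of space the union of balls or caps can cover. Their problem fixes the total density. In Theorem 8 the density is free, and in Theorem 3 the expected number of exceedances may be arbitrarily large. Theorem 5 is what handles this regime.

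The constant $1/e$ also appears in the edge-statistics problem of Alon et al. (2020). For rare increasing events of a product measure, Kahn (2022) and Gladkov (2024) bound away from 1 the probability that exactly one event occurs. Our argument uses the linear structure of half-spaces and does not determine the constant in their setting.

Theorem 5 is a relative of Talagrand's positivity principle for spin glasses (Talagrand, 2011). That principle is derived from the Ghirlanda–Guerra identities, usually after perturbing the Hamiltonian. Here a perturbation would alter the probability being estimated, so we compare two coupled copies instead. Interpolation between coupled copies is standard in that field; see also Chatterjee (2014). The martingale formula for entropy used for Theorem 4 is the one behind Föllmer's drift and stochastic localization (Lehec, 2013; Eldan, 2013).

Our results are asymptotic. The pigeonhole argument in Theorem 5 gives very slow convergence, so the constants $C_\delta$ are large, and we obtain nothing new about the planar problem. We also do not know whether the bounded ratio of offsets in Theorem 3 can be dropped.

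## Appendix A. Proofs of the general results

### A.1 Proof of Theorem 4

Let $Z_i=\langle n_i,g\rangle$, with covariance matrix $R=(\rho_{ij})$. We may assume that $R$ is positive definite. Indeed, replace $R$ by $(1-\delta)R+\delta I$ and let $\delta\downarrow0$. Then $p$ converges, while each $\nu_i$ is lower semicontinuous because it is defined by strict inequalities.

Regard $p$ and $\nu_i$ as functions of the offset vector $u$. Then $p$ is smooth and positive, and $\partial_ip=\varphi(u_i)\nu_i$. Gaussian integration by parts gives
$$\sum_j\rho_{ij}\,\partial_jp=-\mathbb E[Z_i;\,Z\le u].$$
Since all $\rho_{ij}\ge0$, the probability $\mathbb P(Z_j\le u_j\text{ for all }j\ne i\mid Z_i=s)$ is nonincreasing in $s$. Therefore
$$\mathbb E[Z_i\mid Z\le u]\le\mathbb E[Z_i\mid Z_i\le u_i]=-\frac{\varphi(u_i)}{\Phi(u_i)}.$$
Multiplying by $\partial_ip\ge0$ and summing over $i$, we obtain, for every $u$,
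$$\frac{\langle R\nabla p,\nabla p\rangle}{p}\ \ge\ \sum_i\nu_i\,\frac{\varphi(u_i)^2}{\Phi(u_i)}. \tag{5}$$

Let $Z(t)$ be a Brownian motion with covariance $R$, and put $u(t)=(u-Z(t))/\sqrt{1-t}$ for $t<1$. The process $p(u(t))$ is a positive bounded martingale that converges to an indicator as $t\uparrow1$. We have $h(0)=h(1)=0$ and $h''(x)=-1/x$. Itô's formula, with localization and monotone convergence, therefore gives
$$h(p(u))=\frac12\int_0^1\mathbb E\left[\frac{\langle R\nabla p,\nabla p\rangle}{p}(u(t))\right]\frac{dt}{1-t}. \tag{6}$$
In dimension one, this identity reads
$$h(\Phi(u_i))=\frac12\int_0^1\mathbb E\left[\frac{\varphi^2}{\Phi}(u_i(t))\right]\frac{dt}{1-t}. \tag{7}$$

The variable $\nu_i(u(t))$ is a function of $(Z_j(t)-\rho_{ij}Z_i(t))_{j\ne i}$, so it is independent of $u_i(t)$. It is also the conditional probability, at time $t$, of the event defining $\nu_i(u)$, so its mean is $\nu_i(u)$. Inserting (5) into (6) and using (7) proves (3).

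For orthogonal normals, $p=\prod_j\Phi(u_j)$ and $\nu_i=p/\Phi(u_i)$, which gives equality. ∎

### A.2 Proof of Theorem 5

Let $I(z)$ be the first index attaining $F(z)$, and set
$$V(z)=v_{I(z)},\qquad S_D(z)=\{v_i:X_i(z)\ge F(z)-D\},\qquad \operatorname{osc}(S,e)=\max_{v,v'\in S}\langle v-v',e\rangle .$$

**Choice of scales.** Put $\eta=\varepsilon^2/14$. For $t\ge1$, define
$$\lambda=\max\Big(\frac{4L}{\varepsilon},\frac{6\Lambda t}{\eta}\Big),\qquad K=\exp\Big(\frac{c_0^2(2\lambda+\Lambda/\eta)^2}{\eta^2}\Big).$$
Let $t^+$ be the least number at least $t+1$ such that
$$(K+1)\,\vartheta\le\eta,\qquad\text{where }\vartheta=3\sqrt{2\lambda}\,(t^+)^{-1/4}. \tag{8}$$
Set $t_0=1$, $t_{k+1}=t_k^+$ and $T_0=t_{\lceil1/\eta\rceil}$.

Write $Y=B_T$, and let $\mathcal G_t$ be generated by the family and by $(B_s)_{s\le T-t}$. Put
$$m_t=\mathbb E[V(Y)\mid\mathcal G_t],\qquad q(t)=\mathbb E|m_t|^2 .$$
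The function $q$ is nonincreasing with values in $[0,1]$. We may therefore fix $t=t_k$ with $t^+\le T_0$ and
$$q(t)-q(t^+)\le\eta. \tag{9}$$

Let $Y'$ be a conditionally independent copy of $Y$ given $\mathcal G_{t^+}$, and define
$$H(x,y)=\max_{i,j}\big[X_i(x)+X_j(y)-\lambda\langle v_i,v_j\rangle\big].$$
Lemma 9, applied conditionally on $\mathcal G_{t^+}$, gives
$$\mathbb E\big[H(Y,Y)-2F(Y)\big]\le\mathbb E\big[H(Y,Y')-F(Y)-F(Y')\big]. \tag{10}$$

**The left side of (10).** Let $\mathcal B$ be the event that the conclusion of the theorem fails. On $\mathcal B$ we have $H(Y,Y)-2F(Y)\ge\lambda\varepsilon-2L\ge\lambda\varepsilon/2$.

To obtain a bound valid everywhere, let $\pi_i=\mathbb P(I(Y)=i\mid\mathcal G_t)$ and $\Delta=F(Y)-\sum_i\pi_iX_i(Y)\ge0$. Averaging over $(i,j)$ with weights $\pi_i\pi_j$ gives
$$H(Y,Y)-2F(Y)\ge-2\Delta-\lambda|m_t|^2 .$$
The increment $Y-B_{T-t}$ is centred and independent of $\mathcal G_t$. Using this and then the convexity of $F$,
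$$\mathbb E\Delta=\mathbb E\langle V(Y),Y-B_{T-t}\rangle\le\mathbb E\big[F(2Y-B_{T-t})-F(Y)\big]\le3\Lambda t .$$
The last step uses (4) and the fact that $2Y-B_{T-t}$ has the law of $B_{T+3t}$. Since $6\Lambda t\le\lambda\eta$, the left side of (10) is at least
$$\lambda\Big(\frac\varepsilon2\,\mathbb P(\mathcal B)-\eta-q(t)\Big). \tag{11}$$

**The right side of (10).** Let $S=S_{2\lambda}(Y)$ and $S'=S_{2\lambda}(Y')$. The penalty in $H$ lies in $[-\lambda,\lambda]$, so a maximizing pair in $H(Y,Y')$ has $v_i\in S$ and $v_j\in S'$. Consequently
$$\frac{H(Y,Y')-F(Y)-F(Y')}{\lambda}\le-\langle V(Y),V(Y')\rangle+\operatorname{osc}(S,V(Y'))+\max_{v\in S}\operatorname{osc}(S',v). \tag{12}$$
The first term on the right has mean $-q(t^+)$. By Lemma 10 and conditional independence, the second has mean at most $\vartheta$.

For the third term, choose greedily a maximal $\eta$-separated subset $\mathcal N$ of $S$. Let $\xi$ be an independent standard Gaussian vector, and set $\Xi=\mathbb E_\xi F(Y+\xi)-F(Y)$. Then $\Xi\ge0$ by convexity, $\mathbb E\,\Xi\le\Lambda$ by (4), and
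$$\mathbb E_\xi\max_{v\in S}\langle v,\xi\rangle\le2\lambda+\Xi .$$
Markov's inequality and Sudakov minoration show that $|\mathcal N|\le K$ with probability at least $1-\eta$.

On the unit ball, the function $\operatorname{osc}(S',\cdot)$ is 2-Lipschitz and takes values in $[0,2]$. On $\{|\mathcal N|\le K\}$, bound the third term by $2\eta+\sum_{v\in\mathcal N}\operatorname{osc}(S',v)$ and apply Lemma 10 conditionally on $\mathcal G_{t^+}$ and $Y$. This shows that the third term has mean at most $4\eta+K\vartheta$.

By (8), the right side of (10) is at most $\lambda(5\eta-q(t^+))$. Combining this with (9) and (11) gives $\frac\varepsilon2\mathbb P(\mathcal B)\le7\eta$, that is, $\mathbb P(\mathcal B)\le\varepsilon$. ∎

### A.3 Proof of Theorem 3

Fix $G\ge1$, $\tau\ge4\kappa G$, $L>G$ and $\varepsilon\in(0,1)$. In what follows, $U$ is large in terms of these parameters.

**Step 1: the excess is small.** Let $s=G/(2U)$. Suppose that $i$ is isolated at $x$ with $y_i>2s$, and move to $x-sn_i$. If $\rho_{ij}\ge0$, the new $j$th excess is less than $\rho_{ij}(y_i-s)$. If $\rho_{ij}<0$, it is less than $s$. In both cases it is less than $y_i-s$, so $i$ remains the unique maximizer.

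The translated sets are therefore disjoint for different $i$. The translation multiplies the Gaussian density by at least $e^{su_i}\ge e^{G/(2\kappa)}$. Hence, at a cost of $e^{-G/(2\kappa)}$, it suffices to bound the probability of
$$\mathcal E=\{\text{some index }I\text{ is isolated, and }y_I\le G/U\}.$$
On $\mathcal E$ we have $\max_i\langle n_i,g\rangle\le U+G/U$. If $w>2U$, this has probability $o(1)$ by Theorem 1. We therefore assume $w\le2U$.

**Step 2: localization.** Let $B$ be a Brownian motion with $B_{U^2}=Ug$. Define
$$X_i(z)=\langle n_i,z\rangle-Uu_i,\qquad F=\max_iX_i,\qquad T=U^2-\tau,\qquad \ell_i=-X_i(B_T)/\sqrt\tau,$$
and let
$$J=\{i:\sqrt\tau/(2\kappa)\le\ell_i\le2\sqrt\tau\}.$$
Given $g\in\mathcal E$, the Brownian bridge formula gives
$$\ell_I=\sqrt\tau\,\frac{u_I+y_I}{U}-\frac{Uy_I}{\sqrt\tau}+\frac{\sqrt T}{U}\,\zeta$$
with $\zeta$ standard normal. It follows that
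$$\mathbb P(\mathcal E,\ I\notin J)\le2\bar\Phi\big(\sqrt\tau/(4\kappa)\big).$$
On $\mathcal E$ we have $F(B_{U^2})\le G$. Following the maximizer at time $T$ forward, we also get
$$\mathbb P(\mathcal E,\ F(B_T)>L)\le\bar\Phi\big((L-G)/\sqrt\tau\big).$$

**Step 3: positivity.** For every $s\ge0$,
$$\mathbb E\big[F(B_{T+s})-F(B_T)\big]\le(\sqrt{T+s}-\sqrt T)\,w\le2s .$$
Apply Theorem 5 with $\Lambda=2$ and depth $L+2\tau$. Outside an event of probability $\varepsilon$, the inequality $F(B_T)\le L$ implies $\rho_{ij}\ge-\varepsilon$ for all $i,j\in J$.

**Step 4: conclusion.** Condition on such a value of $B_T$. The vector $g'=(B_{U^2}-B_T)/\sqrt\tau$ is standard Gaussian, and $\langle n_i,g'\rangle-\ell_i=Uy_i/\sqrt\tau$. On $\mathcal E\cap\{I\in J\}$, the index $I$ is therefore isolated in the arrangement $(n_i,\ell_i)_{i\in J}$, with excess at most $G$. Lemma 11 now bounds the upper limit of the probability in the theorem by
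$$e^{-G/(2\kappa)}+2\bar\Phi\Big(\frac{\sqrt\tau}{4\kappa}\Big)+\bar\Phi\Big(\frac{L-G}{\sqrt\tau}\Big)+\varepsilon+\frac1{e\,\Phi(\sqrt\tau/(2\kappa))}+\omega(\varepsilon).$$
Let $\varepsilon\to0$, then $L\to\infty$, then $\tau\to\infty$, and finally $G\to\infty$. ∎

## Appendix B. Technical lemmas

In Lemmas 9 and 10, the family $(a_i,v_i)$ is deterministic, $|v_i|\le1$, and the notation is that of Section A.2.

**Lemma 9 (Coupled copies).** *If $\lambda\ge0$ and $Y,Y'$ are independent with law $N(z,tI)$, then $\mathbb EH(Y,Y)\le\mathbb EH(Y,Y')$.*

**Proof.** For $\beta>0$, let
$$H_\beta(x,y)=\beta^{-1}\log\sum_{i,j}\exp\big(\beta[X_i(x)+X_j(y)-\lambda\langle v_i,v_j\rangle]\big),$$
and let $\pi_{ij}$ be the corresponding normalized weights. With $Q_{ijkl}=\langle v_i-v_k,v_j-v_l\rangle$, differentiation gives
$$\operatorname{tr}\nabla_x\nabla_yH_\beta=\frac\beta2\sum_{i,j,k,l}\pi_{ij}\pi_{kl}\,Q_{ijkl}.$$
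Exchanging $j$ and $l$ changes the sign of $Q_{ijkl}$, and $\pi_{ij}\pi_{kl}=\pi_{il}\pi_{kj}\,e^{-\beta\lambda Q_{ijkl}}$. Hence
$$\operatorname{tr}\nabla_x\nabla_yH_\beta=\frac\beta4\sum_{i,j,k,l}\pi_{il}\pi_{kj}\big(e^{-\beta\lambda Q_{ijkl}}-1\big)Q_{ijkl}\le0 .$$
Let $Y,Y_\varrho$ be jointly Gaussian, each with law $N(z,tI)$, with cross-covariance $\varrho tI$. Gaussian integration by parts gives
$$\frac{d}{d\varrho}\,\mathbb EH_\beta(Y,Y_\varrho)=t\,\mathbb E\operatorname{tr}\nabla_x\nabla_yH_\beta(Y,Y_\varrho)\le0 .$$
Integrate over $\varrho\in[0,1]$ and let $\beta\to\infty$. ∎

**Lemma 10 (Width in a fixed direction).** *If $Y\sim N(z,tI)$, $|e|\le1$ and $D>0$, then $\mathbb E\operatorname{osc}(S_D(Y),e)\le3\sqrt D\,t^{-1/4}$.*

**Proof.** By homogeneity we may take $|e|=1$. For $R>0$, the definition of $S_D$ gives
$$R\operatorname{osc}(S_D(y),e)\le2D+F(y+Re)+F(y-Re)-2F(y).$$
On each line parallel to $e$, the function $F$ is convex with slopes in $[-1,1]$. The second difference above is therefore nonnegative, and its integral along the line is at most $2R^2$. The density of $\langle Y,e\rangle$ is at most $(2\pi t)^{-1/2}$, so
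$$\mathbb E\operatorname{osc}(S_D(Y),e)\le\frac{2D}R+\frac R{\sqrt t}.$$
Take $R=\sqrt D\,t^{1/4}$. ∎

**Lemma 11 (Almost nonnegative correlations).** *Fix $0\le a\le b$ and $c>0$. There is a function $\omega$, depending only on $a,b,c$ and tending to 0 at 0, such that every arrangement with $u_i\in[a,b]$ and $\rho_{ij}\ge-\varepsilon$ satisfies*
$$\mathbb P(\text{some }i\text{ is isolated with }y_i\le c)\le\frac1{e\,\Phi(a)}+\omega(\varepsilon).$$

**Proof.** If $i$ is isolated with $y_i\le c$, then $y_j-\rho_{ij}y_i<\rho_{ij}^-c$ for all $j\ne i$. Let $\nu_i^*$ be the probability of this last system of inequalities. By independence, the probability in the lemma is at most $\sum_i\nu_i^*\bar\Phi(u_i)$.

Let $\xi$ be an independent standard normal variable, put $\delta=\varepsilon^{1/4}$, and define
$$\tilde Z_i=\frac{\langle n_i,g\rangle+\sqrt\varepsilon\,\xi}{\sqrt{1+\varepsilon}},\qquad \tilde u_i=\frac{u_i+\delta}{\sqrt{1+\varepsilon}}.$$
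The $\tilde Z_i$ have unit variances and nonnegative correlations.

Condition on $\tilde Z_i=\tilde u_i$, so that $y_i=s:=\delta-\sqrt\varepsilon\,\xi$. Then
$$\tilde Z_j<\tilde u_j\iff y_j-\rho_{ij}y_i<(1-\rho_{ij})\,s .$$
If $s\ge\varepsilon c$, then $(1-\rho_{ij})s\ge\rho_{ij}^-c$. Under the conditioning, $\sqrt\varepsilon\,\xi$ is Gaussian with mean at most $\varepsilon(b+\delta)$ and variance at most $\varepsilon$. Thus $s\ge\varepsilon c$ with conditional probability $1-o(1)$ as $\varepsilon\to0$.

The variables $y_j-\rho_{ij}y_i$ are independent of $(y_i,\xi)$, so $\tilde\nu_i\ge(1-o(1))\nu_i^*$. Moreover,
$$h(\Phi(\tilde u_i))\ge\Phi(\tilde u_i)\bar\Phi(\tilde u_i)\ge(1-o(1))\,\Phi(a)\bar\Phi(u_i).$$
Both estimates are uniform in $u_i\in[a,b]$. Theorem 4 gives $\sum_i\tilde\nu_i\,h(\Phi(\tilde u_i))\le1/e$, and the lemma follows. ∎

## Appendix C. Proof of the result on balls

### C.1 Reduction to periodic sets

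Scale so that $r=d$. Given $C$ and $R$, keep the centres in $[-R-r,R+r]^d$ and repeat them with period $2R+6r$ in each coordinate. This does not change $A(C)\cap[-R,R]^d$. It therefore suffices to prove a bound that is uniform over periodic sets.

Next, as long as some point is at distance at least $2r$ from all centres, add that point and its periodic translates. This process terminates, and it does not decrease the simply covered volume. We may thus assume that
$$D(x):=\operatorname{dist}(x,C)\le2r\qquad\text{for all }x .$$
Below, a uniform point means a point that is uniform modulo the periods.

### C.2 Angles between nearby centres

**Lemma 12.** *Fix $L\ge1$ and $\varepsilon\in(0,1)$. For all large $d$, uniformly in such $C$, a uniform point $x$ satisfies the following with probability at least $1-\varepsilon$: any two centres $c,c'$ within distance $D(x)+L$ of $x$ have $\langle c-x,c'-x\rangle\ge-\varepsilon r^2$.*

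**Proof.** Let $y$ be uniform. For $c\in C$ with $|c-y|\le3r$, put
$$X_c(z)=\frac{|z|^2-|y+z-c|^2}{6r}.$$
This is affine in $z$, with gradient $v_c=(c-y)/(3r)$ of norm at most 1. Let $F$ be the maximum of these functions, and let
$$F^*(z)=\frac{|z|^2-D(y+z)^2}{6r}.$$
Since $y+B_t$ is uniform, $\mathbb EF^*(B_t)$ equals $t/6$ plus a constant.

We have $F=F^*$ when $|z|\le r$. For $|z|>r$, the bounds $-|z|-r\le F(z)\le F^*(z)\le|z|^2/(6r)$ give $F^*(z)-F(z)\le3|z|^4/r^3$.

Take $T=T_0(1,L,\varepsilon/10)$. Then $\mathbb E(F^*-F)(B_T)\le3T^2(d+2)/d^2\to0$, so (4) holds with $\Lambda=1$ for large $d$.

Now put $x=y+B_T$, and note that $|B_T|/r\to0$ in probability. With probability $1-o(1)$, every centre within $D(x)+L$ of $x$ therefore belongs to the family and satisfies
$$F(B_T)-X_c(B_T)\le\frac{L(4r+L)}{6r}\le L .$$
For two such centres,
$$\langle v_c,v_{c'}\rangle=\frac{\langle c-x,c'-x\rangle}{9r^2}+o(1)$$
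uniformly. Theorem 5, with $\varepsilon/10$ in place of $\varepsilon$, proves the lemma. ∎

### C.3 Proof of Theorem 8

Fix $G\ge1$, $\delta,\varepsilon\in(0,1)$, $\tau\ge8G+2$ and $L>\tau+4G+1$. Let $x_0$ be uniform, let $\xi$ be an independent standard Gaussian vector, and put $x=x_0+\sqrt\tau\,\xi$. Modulo the periods, $x$ is also uniform and independent of $\xi$. With probability $1-o(1)$,
$$\big|\tau|\xi|^2-\tau r\big|\le\delta r . \tag{13}$$

**Step 1: the depth is bounded above and below.** Move each point of $A(C)\cap\{D\le r-2G\}$ a distance $G$ radially away from its centre. That centre remains the unique nearest one, so the map is injective. Its Jacobian is at least $(1+G/r)^{d-1}$. The original set therefore has density at most $e^{-G}+o(1)$.

Next, shrink each Voronoi cell towards its centre by the factor $1-3\delta/r$. This maps $\{D\le r\}$ into $\{D\le r-3\delta\}$, so
$$\mathbb P(r-3\delta<D(x)\le r)\le1-(1-3\delta/d)^d\le3\delta .$$
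It remains to bound the probability of the event $\mathcal E$ that (13) holds, $x\in A(C)$, and $r-2G<D(x)\le r-3\delta$. On $\mathcal E$, let $c_*$ be the centre covering $x$.

**Step 2: localization.** Define
$$J=\{c\in C:r^2\le|c-x_0|^2\le r^2+2r\tau\}.$$
We have
$$|c_*-x_0|^2=D(x)^2+2\sqrt\tau\,\langle c_*-x,\xi\rangle+\tau|\xi|^2 .$$
Conditioning on $x$ modulo the periods, and using (13) and $4G+\delta\le\tau/2$, gives
$$\mathbb P(\mathcal E,\ c_*\notin J)\le2\bar\Phi(\sqrt\tau/4).$$

Suppose instead that $D(x_0)<r-L$, and follow the centre nearest to $x_0$. Under (13),
$$D(x)^2\le r^2-Lr+2r\sqrt\tau\,|\zeta|+(\tau+1)r,$$
where $\zeta$ is standard normal given $x_0$. Since $D(x)^2>r^2-4Gr$ on $\mathcal E$,
$$\mathbb P\big(\mathcal E,\ D(x_0)<r-L\big)\le2\bar\Phi\Big(\frac{L-\tau-1-4G}{2\sqrt\tau}\Big).$$

**Step 3: positivity.** For $c\in J$, put $n_c=(c-x_0)/|c-x_0|$. If $D(x_0)\ge r-L$, every centre in $J$ is within $D(x_0)+L+\tau$ of $x_0$. By Lemma 12, outside an event of probability $\varepsilon$ we then have $\langle n_c,n_{c'}\rangle\ge-\varepsilon$ for all $c,c'\in J$.

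**Step 4: conclusion.** Condition on such an $x_0$. For $c\in J$, set
$$\ell_c=\frac{|c-x_0|^2-r^2+(\tau+\delta)r}{2\sqrt\tau\,|c-x_0|}.$$
For large $d$ these offsets lie in $[\sqrt\tau/3,\,2\sqrt\tau]$. Expanding $|x-c|^2$ gives
$$\langle n_c,\xi\rangle-\ell_c=\frac{r^2-|x-c|^2+\tau|\xi|^2-(\tau+\delta)r}{2\sqrt\tau\,|c-x_0|}.$$
On $\mathcal E\cap\{c_*\in J\}$, this excess is negative for every $c\ne c_*$. For $c=c_*$ it lies in $(0,2G]$, because $3\delta r\le r^2-D(x)^2\le4Gr$. Thus $c_*$ is isolated in the arrangement $(n_c,\ell_c)_{c\in J}$, and Lemma 11 applies. We conclude that
$$\limsup_{d\to\infty}\theta_d\le e^{-G}+3\delta+2\bar\Phi\Big(\frac{\sqrt\tau}4\Big)+2\bar\Phi\Big(\frac{L-\tau-1-4G}{2\sqrt\tau}\Big)+\varepsilon+\frac1{e\,\Phi(\sqrt\tau/3)}+\omega(\varepsilon).$$
Let $\varepsilon\to0$, then $L\to\infty$, then $\tau\to\infty$, and finally $G\to\infty$ and $\delta\to0$. ∎
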